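\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cora}[thma]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Problem}
\newtheorem{problem}[theorem]{Open Problem}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Hh}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\Ll}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Pp}{\mathcal P}
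\newcommand{\Q}{\mathcal Q}
\newcommand{\hA}{\widehat{\mathcal A}}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\hD}{\widehat{\mathcal D}}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\hQ}{\widehat{\mathcal Q}}
\newcommand{\sC}{\mathscr C}
\newcommand{\sU}{\mathscr U}
\newcommand{\F}{\mathbb F}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}

\title[Solidity in ultrapowers]{Solidity in ultrapowers and its applications to elementary equivalence of II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\Ll(\F_2)$ and $\Ll(\F_2\times\F_2)$ are not elementarily equivalent, i.e.\ they have no isomorphic ultrapowers. More generally, if the von Neumann algebra of a product of $r$ non-amenable icc biexact groups is elementarily equivalent to a tensor product of $m$ arbitrary II$_1$ factors, then $m\leq r$. In particular, every factor elementarily equivalent to a free or hyperbolic group factor is prime. The proof rests on a form of solidity that holds in ultrapowers. We also establish its relative version for relatively hyperbolic groups, and use it to compute a new first-order invariant of their factors.
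\end{abstract}

\maketitle

\section{Introduction}

Two II$_1$ factors $\M$ and $\N$ are \emph{elementarily equivalent}, written $\M\equiv\N$, if some ultrapower of $\M$ is isomorphic to some ultrapower of $\N$, or equivalently if they have the same first-order theory. The study of this relation was begun by Farah, Hart and Sherman \cite{FHS14}, who showed that it preserves property Gamma and the McDuff property. It has since been guided by the following question: \emph{Which of the features that distinguish II$_1$ factors can still be seen in their ultrapowers?}

Using central sequences, Boutonnet, Chifan and Ioana found a continuum of elementary equivalence classes \cite{BCI17}. Factors without property Gamma proved harder to separate, and the first explicit pair was constructed in \cite{CIKE23}. Recently Peterson \cite{Pet26} brought property (T) and malleable deformations into the subject. He proved that $\Ll(\F_2)$ is elementarily equivalent neither to a property (T) factor nor to a matrix ultraproduct, and he produced a continuum of classes of full factors. Matrix ultraproducts were then distinguished from one another in \cite{AG26,AT26}.

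One of the classical ways to tell full factors apart is through their tensor decompositions. Ge proved that $\Ll(\F_2)$ is prime \cite{Ge98}. Ozawa proved that hyperbolic group factors are solid \cite{Oza04}, and Ozawa and Popa showed that a tensor product of $r$ such factors cannot be split into more than $r$ II$_1$ factors \cite{OP04}. For relatively hyperbolic groups with exact, residually finite peripheral subgroups, solidity relative to the peripheral structure was obtained by Ariza Mejia, Amaraweera, Chifan and Khan \cite{AACK25}, building on \cite{IPP08,CS13,Oya23}. Residual finiteness was later removed in \cite{CTY26}. None of these results applies to elementary equivalence. Indeed, every ultrapower $\M^\omega$ is prime \cite{FGL06}, and none is solid, since $\M^\omega$ contains $\Ll(\F_2\times\F_2)$.

In this paper we show that solidity and relative solidity do hold in ultrapowers for commuting subalgebras that satisfy the same spectral gap inequalities as the two legs of a tensor product. This extends the theorem of Ge and the bound of Ozawa and Popa from a single factor to its whole elementary equivalence class.

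\section{Main results}

Our main goal is to settle the following problem.

\begin{question}\label{mainq}
Is $\Ll(\F_2)$ elementarily equivalent to $\Ll(\F_2)\ot\Ll(\F_2)$? More generally, can the factor of an icc hyperbolic group be elementarily equivalent to a tensor product of two II$_1$ factors?
\end{question}

To the best of our knowledge even the first question was open. The closest earlier result is the description in \cite[Theorem 1.3]{Pet26} of the property (T) subfactors of $\Ll(\F_2)^\omega$ with factorial relative commutant. As noted there, that description also holds for $\Ll(\F_2)\ot\Ll(\F_2)$, so it does not separate the two. We answer both questions negatively.

\begin{thma}\label{A}
Let $G_1,\ldots,G_r$ be non-amenable icc biexact groups and let $t>0$. If $\N_1,\ldots,\N_m$ are any II$_1$ factors such that
$$\Ll(G_1\times\cdots\times G_r)^t\equiv\N_1\ot\cdots\ot\N_m,$$
then $m\leq r$.
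\end{thma}

\begin{cora}\label{B}
If $G$ is a non-amenable icc biexact group, then every II$_1$ factor elementarily equivalent to $\Ll(G)$ is prime. Moreover, no two of the tensor powers $\Ll(G)^{\bar\otimes r}$, $r\geq1$, are elementarily equivalent, even up to amplification.
\end{cora}

Biexact groups include free groups, hyperbolic groups \cite{BO08}, and finitely generated groups hyperbolic relative to biexact subgroups \cite{Oya23}. Many of them have property (T), so that methods based on malleable deformations are not available.

A tensor decomposition of a full factor is witnessed by two finite tuples of unitaries $S,T$ satisfying a short list of $\|\cdot\|_2$-inequalities. We call any two tuples satisfying these inequalities a \emph{tensor pair} (Definition \ref{pair}). Our next result locates all tensor pairs in the ultrapower of a relatively hyperbolic group factor. It is an ultrapower counterpart of the relative solidity theorem of \cite{AACK25}.

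\begin{thma}\label{C}
Let $G$ be a finitely generated group that is hyperbolic relative to an exact icc subgroup $H$, and let $\M=\Ll(G)$. Let $\omega$ be a free ultrafilter on $\mathbb N$ and let $(S,T)$ be a tensor pair in $\M^\omega$. Then there is a unitary $w\in\M^\omega$ such that
$$w^*\big((S'\cap\M^\omega)\vee(T'\cap\M^\omega)\big)w\subseteq\Ll(H)^\omega.$$
\end{thma}

Tensor pairs give rise to a numerical invariant of elementary equivalence, the \emph{tensor rank} $\rk(\M)$, which these results allow us to compute.

\begin{cora}\label{Dcor}
Let $H$ be a product of $r$ non-amenable icc biexact groups, and let $G$ be a finitely generated group hyperbolic relative to $H$. Then $\rk(\Ll(G))=\rk(\Ll(H))=r$. In particular, every positive integer is the tensor rank of the factor of an icc property (T) group.
\end{cora}

The plan of the proof of Theorem \ref{C} resembles that of \cite{AACK25}. There, a spectral gap argument first confines a relative commutant to elements of bounded length with respect to the peripheral structure. These elements are then placed in a free product, where bounded length forces intertwining into a free factor. We carry out two analogous steps at a single coordinate of the ultrapower, where commutation is only approximate. The free product is supplied by a second ultrapower instead of a Dehn filling. Theorem \ref{A} uses the first step and Theorem \ref{C} uses both.

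The main obstacle is that the first step needs a weakly null sequence in the commutant. A diffuse commutant in $\M^\omega$ may be compact at each coordinate, as happens for ultraproducts of matrix subalgebras. Theorem \ref{noncompact} rules this out for tensor pairs by a variational argument. It is similar in spirit to the analysis of centralizers of sofic approximations by Kun and Thom \cite{KT19}. Its last step adapts ideas of Connes and Haagerup \cite{Con76,Haa85b}, which were used in ultraproducts in \cite{Pet26}. The use of spectral gap to control commutants in first-order terms goes back to \cite{Gol23}.

\section{Preliminaries on groups}

All groups are countable, and icc groups are assumed to be infinite.

\subsection{Relative biexactness}
Let $H\leqslant G$. A subset of $G$ is \emph{small relative to $H$} if it is covered by finitely many sets $aHb$ with $a,b\in G$. The group $G$ is \emph{biexact relative to $H$} if it is exact and there is a map $\mu:G\to\mathrm{Prob}(G)$ such that
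\begin{equation}\label{mu}
\{g\in G:\|\mu(agb)-a\mu(g)\|_1>\varepsilon\}\text{ is small relative to }H
\end{equation}
for all $a,b\in G$ and $\varepsilon>0$. When $H$ is trivial, $G$ is called \emph{biexact}. See \cite[Sections 15.1--15.2]{BO08} for equivalent definitions. The next result sharpens the conclusions drawn from arrays in \cite{Oya23,AACK25}. We need it only for Theorem \ref{C} and Corollary \ref{Dcor}.

\begin{theorem}[\cite{CTY26}]\label{cty}
A finitely generated group that is hyperbolic relative to an exact subgroup $H$ is biexact relative to $H$.
\end{theorem}

\subsection{Peripheral subgroups}

\begin{proposition}\label{periph}
Let $G$ be hyperbolic relative to $H$.
\begin{enumerate}
\item \cite[Proposition 4.33]{DGO17} The group $H\cap gHg^{-1}$ is finite for every $g\notin H$.
\item (\cite{CDS23}; see \cite[Corollary 2.7]{ACFI26}) For every finite $F\subset G\setminus H$ there is a finite $F'\subset H$ such that $g_1h_1\cdots g_lh_l\neq1$ whenever $l\geq1$, $g_i\in F$ and $h_i\in H\setminus F'$.
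\end{enumerate}
\end{proposition}

By (1), $G$ is icc whenever $H$ is, and the $\Ll(H)$-bimodule $\ell^2(G\setminus H)$ is contained in a multiple of the coarse bimodule. We also recall that for every finitely generated group $H$ there is a property (T) group hyperbolic relative to $H$ \cite[Theorem 1.1]{AMO07}.

\section{Preliminaries on von Neumann algebras}

\subsection{Iterated ultrapowers}
From now on $\M$ denotes a II$_1$ factor with separable predual. We write $L(x)$ and $R(x)$ for left and right multiplication by $x$. Fix free ultrafilters $\omega,\nu$ on $\mathbb N$ and put $\hM=\M^\nu$. The same notation is used for subalgebras of $\M$. Applying the inclusion $\M\subset\hM$ in each coordinate gives
$$\M^\omega\subset\hM^\omega.$$
An element $x\in\hM^\omega$ is represented by a bounded sequence $(x_n)_n$ in $\hM$, and each $x_n$ by a bounded sequence $(x_{n,k})_k$ in $\M$. \emph{Limits in $n$ are always taken along $\omega$, and limits in $k$ along $\nu$.} Note that $E_\M(x_n)$ is the weak limit of $(x_{n,k})_k$, and $E_{\M^\omega}(x)=(E_\M(x_n))_n$. We view $L^2(\hM)$ inside the Hilbert space ultrapower $L^2(\M)^\nu$, on which $\mathbb B(L^2\M)$ acts.

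\begin{lemma}\label{copy}
For every $x\in\hM$ there is $x'\in\hM$ that has the same $*$-moments with coefficients in $\M$ and satisfies $E_\M(xcx')=E_\M(x)cE_\M(x)$ for all $c\in\M$.
\end{lemma}

\begin{proof}
Write $x=(x_k)$ and let $(c_i)$ be $\|\cdot\|_2$-dense in $(\M)_1$. Enumerate the $*$-moments with coefficients among the $c_i$. Choose $l(k)$ so that the first $k$ of these moments of $x_{l(k)}$ are within $1/k$ of those of $x$, and so that $|\tau(c_ix_kc_j(x_{l(k)}-E_\M(x)))|\leq1/k$ for $i,j\leq k$. Put $x'=(x_{l(k)})_k$.
\end{proof}

\subsection{Tensor pairs}\label{pairs}
For a finite tuple $S$ of unitaries put
$$|x|_S=\Big(\sum_{s\in S}\|sx-xs\|_2^2\Big)^{1/2},\qquad\Delta_Sx=\sum_{s\in S}(2x-sxs^*-s^*xs),$$
so that $\langle\Delta_Sx,x\rangle=|x|_S^2$.

\begin{definition}\label{pair}
Two nonempty finite tuples $S,T$ of unitaries in a II$_1$ factor $\N$ form a \emph{tensor pair} if there is $\kappa>0$ such that the following conditions, and those obtained by exchanging $S$ and $T$, hold for all $x,y,y_s\in(\N)_1$:
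\begin{enumerate}
\item[(P1)] $st=ts$ for all $s\in S$, $t\in T$;
\item[(P2)] $|x|_S\leq\kappa\|\Delta_Sx\|_2$;
\item[(P3)] $\|[x,y]\|_2\leq\kappa(|x|_S+|y|_T)$ and $\|x-\tau(x)\|_2\leq\kappa(|x|_S+|x|_T)$;
\item[(P4)] $\|x\|_2\leq\kappa\sum_{s\in S}(\|sx-xy_s\|_2+|y_s|_S)$.
\end{enumerate}
For $m\geq2$, an \emph{$m$-system} is a family $S_1,\ldots,S_m$ such that $(S_i,S_{\hat\imath})$ is a tensor pair for every $i$, where $S_{\hat\imath}$ is the concatenation of the $S_j$ with $j\neq i$. The \emph{tensor rank} $\rk(\N)$ is the supremum of those $m$ for which $\N^\omega$ contains an $m$-system. We set $\rk(\N)=1$ if there are none.
\end{definition}

Fix $\kappa$ and the lengths of the tuples. Define the \emph{defect} of $S_1,\ldots,S_m$ as the supremum of the amounts by which these conditions fail, with (P1) measured in $\|\cdot\|_2$. It is a supremum of a uniformly continuous expression over a power of the unit ball. Hence the defect of a family in an ultrapower is the limit of the defects of its unitary lifts. This has three consequences.
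\begin{enumerate}
\item[(a)] An $m$-system remains one in any subfactor that contains it.
\item[(b)] An $m$-system in $\M^\omega$ remains one in $\hM^\omega$.
\item[(c)] The infimum of all defects is the same in $\N$ as in any ultrapower of $\N$, and it is attained in $\N^\omega$. Thus \emph{elementarily equivalent factors have the same tensor rank}.
\end{enumerate}

\begin{lemma}\label{lower}
Let $\Q=\N_1\ot\cdots\ot\N_m\subseteq\N$ be II$_1$ factors. Assume that no $\N_i$ has property Gamma and that the $\Q$-bimodule $L^2\N\ominus L^2\Q$ is contained in a multiple of the coarse one. Then $\rk(\N)\geq m$.
\end{lemma}

\begin{proof}
Assume $m\geq2$. By \cite[Theorem 2.1]{Con76} and \cite[Lemma 2.2]{Haa85a} there are finite tuples $S_i\subset\sU(\N_i)$ and $c>0$ with
$$\|x-\tau(x)\|_2\leq c|x|_{S_i}\ \ (x\in\N_i),\qquad\Big\|\sum_{s\in S_i}s\otimes\bar s\Big\|_{\min}<|S_i|.$$
If $\N_i$ is not separable, choose $S_i$ in a separable elementary subfactor. Let $I$ be a nonempty proper set of indices and let $S$ be the concatenation of the $S_i$, $i\in I$. Write $\Q=\N_I\ot\N_{I^c}$. Using the first inequality on $L^2\Q$ and the second on $L^2\N\ominus L^2\Q$, we find $c'$ such that
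\begin{equation}\label{gap}
\|x-E_{\N_{I^c}}(x)\|_2\leq c'|x|_S\quad\text{for all }x\in\N.
\end{equation}
This gives (P2) and (P3), and (P1) is clear.

By \eqref{gap}, it suffices to check (P4) for $y_s\in(\N_{I^c})_1$. The $\N_I$-$\N_{I^c}$ bimodule $L^2\N$ is contained in a multiple of the coarse one. By Haagerup's Cauchy--Schwarz inequality \cite[Lemma 2.4]{Haa85a}, the operator $x\mapsto\sum_ss^*xy_s$ on $L^2\N$ therefore has norm at most $\|\sum_ss\otimes\bar s\|^{1/2}|S|^{1/2}=|S|-\delta$, with $\delta>0$. Hence $\delta\|x\|_2\leq\sum_s\|x-s^*xy_s\|_2$.
\end{proof}

Given a tensor pair $(S,T)$ in $\M^\omega$, we fix unitary lifts $s=(s_n)$, $t=(t_n)$ and always write
$$\A=T'\cap\M^\omega,\quad\B=S'\cap\M^\omega,\quad\hA=T'\cap\hM^\omega,\quad\hB=S'\cap\hM^\omega.$$
Then $S\subset\A$ and $T\subset\B$. By (P3) and (b), the algebras $\hA$ and $\hB$ commute, and $\A$, $\B$ are factors. Also $E_{\M^\omega}(\hA)=\A$.

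\begin{lemma}\label{lift}
There are trace preserving u.c.p.\ maps $\Phi_n:\M\to\M$, with $0\leq\Phi_n\leq1$ as operators on $L^2\M$, which induce $E_\A$ on $\M^\omega$ and $E_{\hA}$ on $\hM^\omega$.
\end{lemma}

\begin{proof}
Let $\Psi_n=1-\Delta_{T_n}/(4|T|)$, where $T_n=(t_n)_{t\in T}$. By (P2) there is $0<\beta<1$ such that the induced map $\Psi$ satisfies $\|\Psi^i-E_{\hA}\|\leq\beta^i$ on $L^2(\hM^\omega)$. Write $\|\cdot\|_{\infty,2}$ for the norm of maps $\M\to L^2\M$. Let $l(n)\leq n$ be the largest integer such that $\|\Psi_n^i-\Psi_n^j\|_{\infty,2}\leq3\beta^i$ for all $1\leq i\leq j\leq l(n)$. Then $l(n)\to\infty$, and $\Phi_n=\Psi_n^{l(n)}$ has the required properties.
\end{proof}

\subsection{Bimodules inside the ultrapower}\label{circ}
Suppose $\M=\Q\ot\Pp$, where $\Pp$ is a II$_1$ factor and $\Q=\mathbb C$ is allowed. Put
$$\Hh=L^2\langle\M,e_\Q\rangle=L^2\M\otimes_\Q L^2\M=L^2\Q\otimes L^2\Pp\otimes L^2\Pp.$$
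By Popa's theorem \cite{Pop95}, $\Pp^\nu$ contains a standard circular element $\mathsf c$ that is $*$-free from $\Pp$. The formula $W(a\otimes_\Q b)=a\mathsf cb$ defines an isometric $\M$-bimodule map $W:\Hh\to L^2\hM$. In the faithful representation of $\M\vee\{\mathsf c\}$ on the full Fock space of $\Hh\oplus\Hh$ \cite{Shl99} we have
\begin{equation}\label{fock}
W\xi=\ell_1(\xi)+\ell_2(\xi^*)^*,
\end{equation}
where the creation operators satisfy $\ell_i(a\otimes b)^*\ell_i(a'\otimes b')=b^*E_\Q(a^*a')b'$. Call $\xi$ \emph{$C$-bounded} if $\|a\xi\|,\|\xi a\|\leq C\|a\|_2$ for all $a\in\M$. For such $\xi$, \eqref{fock} gives $W\xi\in\hM$ and $\|W\xi\|\leq2C$.

We say that an $\M$-bimodule $\K$ is \emph{left $\Q$-amenable} if the left action extends to a u.c.p.\ map $\Theta:\langle\M,e_\Q\rangle\to\mathbb B(\K)$ whose range commutes with the right action. The next lemma is a variant of Ozawa's argument \cite{Oza04}, \cite[Section 15.1]{BO08}.

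\begin{lemma}\label{ao}
Let $G$ be icc and biexact relative to $H$, and let $\M=\Q\ot\Ll(G)$. Let $\K\subset L^2\hM$ be the orthogonal complement of the subspaces $u_a(\Q\ot\Ll(H))^\nu u_b$, $a,b\in G$. Then $\K$ is a left $\Q$-amenable $\M$-bimodule.
\end{lemma}

\begin{proof}
Consider the following C$^*$-subalgebras of $\mathbb B(L^2\M)$:
$$\mathcal E_0=C^*(L(\Q),L(G),R(\Q)),\quad\mathcal E=C^*(L(\M),R(\Q)),\quad\mathcal C=C^*(R(G)).$$
They leave $\K\subset L^2(\M)^\nu$ invariant, and we denote the resulting representations by $\pi$. Define an isometry $V:\ell^2G\to\ell^2G\otimes\ell^2G$ by $V\delta_g=\sum_h\mu(g)(h)^{1/2}\delta_h\otimes\delta_{h^{-1}g}$. The operator $VL(u_a)R(u_b)-(L(u_a)\otimes R(u_b))V$ sends the $\delta_g$ to orthogonal vectors of norm at most $\|\mu(agb)-a\mu(g)\|_1^{1/2}$. If $(\xi_k)\in\K$, then the mass of $\xi_k$ on any small subset of $G$ tends to zero. So by \eqref{mu}, the maps $1\otimes V$ asymptotically intertwine the product representation of $\mathcal E_0\odot\mathcal C$ on $\K$ with the spatial one. Thus $\pi\times\pi$ is continuous on $\mathcal E_0\otimes_{\min}\mathcal C$.

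Let $\mathcal S$ be the C$^*$-algebra of bounded nets $(a_i)$ in $\mathcal E_0$, over a sufficiently large fixed directed set, such that $\pi(a_i)$ converges $*$-strongly. By Kaplansky's theorem the limit map $q:\mathcal S\to\pi(\mathcal E_0)''$ is onto. The representation $q\times\pi$ of $\mathcal S\odot\mathcal C$ is min-continuous, being a pointwise strong limit of such representations, and it vanishes on $\ker q\otimes\mathcal C$. Since $\mathcal C$ is exact, it descends to $\pi(\mathcal E_0)''\otimes_{\min}\mathcal C$. The left action of $\M$ on $\K$ is normal, so $\pi(\mathcal E)\subset\pi(\mathcal E_0)''$. Hence $\pi\times\pi$ is continuous on $\mathcal E\otimes_{\min}\mathcal C$.

Extend it by Arveson's theorem to $\mathbb B(L^2\M)\otimes_{\min}\mathcal C$, and let $\Theta$ be the restriction to $\langle\M,e_\Q\rangle\otimes1$. Both $R(\Q)\otimes1$ and $1\otimes\mathcal C$ lie in the multiplicative domain and commute with $\langle\M,e_\Q\rangle\otimes1$. So the range of $\Theta$ commutes with the right actions of $\Q$ and $G$, and hence with that of $\M$.
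\end{proof}

\section{Structural results for ultrapowers}

\subsection{Commutants of tensor pairs are not compact}
The following theorem holds for every separable II$_1$ factor $\M$. It provides the weakly null sequences used in the rest of the section.

\begin{theorem}\label{noncompact}
For every tensor pair in $\M^\omega$ we have $\hA\not\subset\M^\omega$ and $\hB\not\subset\M^\omega$.
\end{theorem}

We first introduce some notation. For a finite family $(x_j)$ in $\M$, consider the positive finite rank operator $\rho=\sum_j\langle\,\cdot\,,x_j\rangle x_j$ on $L^2\M$ and put
$$\mathsf l(\rho)=\sum_jx_jx_j^*,\qquad\mathsf r(\rho)=\sum_jx_j^*x_j.$$
Since $\Tr(\rho L(a))=\tau(a\,\mathsf l(\rho))$ and $\Tr(\rho R(a))=\tau(a\,\mathsf r(\rho))$, these depend only on $\rho$, and do so monotonically. Let $\sC$ be the convex set of all such $\rho$ with $\mathsf l(\rho)\leq1$ and $\mathsf r(\rho)\leq1$. Its elements have trace at most $1$. If $0\leq\rho'\leq\rho\in\sC$ then $\rho'\in\sC$. The set $\sC$ is invariant under conjugation by $L(u)R(v)$ for $u,v\in\sU(\M)$. By the Kadison--Schwarz inequality it is also invariant under $\rho\mapsto\Phi_n\rho\Phi_n$.

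For $\rho\in\sC$ let $X=\sum_j\epsilon_jx_j$, where the $\epsilon_j$ are independent and uniform on the unit circle. Then for $Z\in\mathbb B(L^2\M)$,
\begin{equation}\label{random}
\mathbb E\langle ZX,X\rangle=\Tr(\rho Z),\qquad\mathbb E\|X\|_4^4\leq\tau(\mathsf l(\rho)^2)+\tau(\mathsf r(\rho)^2)\leq2.
\end{equation}
The truncation $X^{(K)}=X1_{[0,K]}(|X|)$ satisfies $\|X^{(K)}\|\leq K$ and $\|X-X^{(K)}\|_2\leq\|X\|_4^2/K$. Consequently $\Tr(Z\rho Z^*)\leq2K^2\|Z\|_{\infty,2}^2+4\|Z\|^2/K^2$. Call a bounded sequence $Z_n\in\mathbb B(L^2\M)$ \emph{negligible} if $\|Z_n\|_{\infty,2}\to0$. For such a sequence we obtain
\begin{equation}\label{negl}
\sup_{\rho\in\sC}|\Tr(\rho Z_n)|^2\leq\sup_{\rho\in\sC}\Tr(Z_n\rho Z_n^*)\longrightarrow0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{noncompact}]
By symmetry it suffices to assume $\hA\subset\M^\omega$ and reach a contradiction. For $\lambda\geq0$ define
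$$J_{n,\lambda}(\rho)=\Tr(\rho\Phi_n)-\lambda\Tr(\rho^2),\qquad F_n(\lambda)=\sup_{\rho\in\sC}J_{n,\lambda}(\rho).$$
The function $F_n$ is $1$-Lipschitz, and $F_n(0)=1$ because $\Phi_n(1)=1$.

\begin{claim}\label{cl1}
For $\omega$-almost every $n$ there is $\lambda_n>0$ with $F_n(\lambda_n)=1/2$.
\end{claim}

\noindent\emph{Proof of Claim \ref{cl1}.}
Otherwise $F_n(\lambda)>1/2$ for all $\lambda$ and $\omega$-almost every $n$. Fix such an $n$ and finite rank projections $\Pi_k\nearrow1$ on $L^2\M$. For each $\lambda$ there is $\rho\in\sC$ with $\Tr(\rho\Phi_n)\geq1/3$ and $\Tr(\rho^2)\leq1/\lambda$. Taking $\lambda$ large we can arrange $\Tr(\rho\Pi_k)\leq1/(12k)$. By \eqref{random}, some value $X_{n,k}$ of the associated random element satisfies
$$\langle\Phi_nX_{n,k},X_{n,k}\rangle\geq\tfrac16+\tfrac1{24}\|X_{n,k}\|_4^4+k\|\Pi_kX_{n,k}\|_2^2.$$
The left side is at most $\|X_{n,k}\|_4^2$. It follows that $\|X_{n,k}\|_4^2\leq24$, that $X_{n,k}\to0$ weakly in $k$, and that $\|\Phi_nX_{n,k}\|_2\geq1/30$. The truncations $X_{n,k}^{(K)}$ then define $y\in\hM^\omega$ with
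$$\|E_{\M^\omega}(y)\|_2\leq24/K,\qquad\|E_{\hA}(y)\|_2\geq1/30-24/K.$$
For large $K$ this contradicts $\hA\subset\M^\omega$.\hfill$\blacksquare$
\medskip

Write $J_n=J_{n,\lambda_n}$ and choose $\rho_n\in\sC$ with $J_n(\rho_n)\to1/2$. For $0\leq\alpha\leq1$ the function $z\mapsto\alpha z-\lambda_nz^2$ decreases on $[1/\lambda_n,\infty)$. So replacing $\rho_n$ by $\min(\rho_n,1/\lambda_n)$ does not decrease $J_n$, and we may assume $\lambda_n\rho_n\leq1$.

\begin{claim}\label{cl2}
For every $s\in S$ we have $\lambda_n\|[L(s_n),\rho_n]\|_{\HS}^2\to0$.
\end{claim}

\noindent\emph{Proof of Claim \ref{cl2}.}
Let $\rho_n'=L(s_n)\rho_nL(s_n)^*\in\sC$. Since $s\in\A$, the sequence $L(s_n)^*\Phi_nL(s_n)-\Phi_n$ is negligible. So $J_n(\rho'_n)\to1/2$ by \eqref{negl}. The claim follows from
$$\tfrac12\geq J_n\Big(\frac{\rho_n+\rho_n'}2\Big)=\frac{J_n(\rho_n)+J_n(\rho_n')}2+\frac{\lambda_n}4\|\rho_n-\rho_n'\|_{\HS}^2.\eqno\blacksquare$$

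\begin{claim}\label{cl3}
We have $\lim_n\lambda_n\Tr(\rho_n^2)>0$.
\end{claim}

\noindent\emph{Proof of Claim \ref{cl3}.}
Suppose the limit is zero, so that $\Tr(\rho_n\Phi_n)\to1/2$. Let $\sigma_n=\Phi_n\rho_n\Phi_n\in\sC$. The sequences $\Phi_n^2-\Phi_n$ and $\Phi_n^3-\Phi_n$ are negligible, so both $\Tr(\sigma_n)$ and $\Tr(\sigma_n\Phi_n)$ tend to $1/2$. For $t\in T$ the sequence $Z_n=(\Ad t_n-1)\Phi_n$ is negligible, and by Cauchy--Schwarz
$$\|t_n\mathsf l(\sigma_n)t_n^*-\mathsf l(\sigma_n)\|_1\leq2\Tr(Z_n\rho_nZ_n^*)^{1/2}\to0.$$
The same holds for $\mathsf r$. Thus $(\mathsf l(\sigma_n))_n$ and $(\mathsf r(\sigma_n))_n$ are positive elements of trace $1/2$ in the factor $\A$.

By Dixmier's theorem, each of these two elements has a finite average of $\sU(\A)$-conjugates of norm less than $3/5$. Average $\sigma_n$ accordingly over conjugations by $L(u_n)R(v_n)$, with $u,v\in\sU(\A)$, and call the result $\sigma_n'\in\sC$. Then $(\mathsf l(\sigma_n'))_n$ and $(\mathsf r(\sigma_n'))_n$ have norm less than $3/5$ in $\M^\omega$. Since $E_\A$ is $\A$-bimodular, \eqref{negl} gives $\Tr(\sigma_n'\Phi_n)\to1/2$.

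The projections $p_n=1_{[0,2/3]}(\mathsf l(\sigma_n'))$ and $q_n=1_{[0,2/3]}(\mathsf r(\sigma_n'))$ have traces tending to $1$. Put $P_n=L(p_n)R(q_n)$ and $\sigma_n''=\frac32P_n\sigma_n'P_n$. Then $\sigma_n''\in\sC$ and $\|\sigma''_n\|_{\HS}\leq\frac32\|\rho_n\|_{\HS}$. As $P_n\Phi_nP_n-\Phi_n$ is negligible, we get $J_n(\sigma_n'')\to3/4$. This contradicts $F_n(\lambda_n)=1/2$.\hfill$\blacksquare$
\medskip

Next we extract almost invariant finite dimensional subspaces. Let $z_n=\lambda_n\rho_n$ and $\mathrm{tr}_n=\Tr/\lambda_n$. Then $0\leq z_n\leq1$ and $\mathrm{tr}_n(z_n)\leq1$. By Claim \ref{cl3} there is $0<\gamma<1$ with $\mathrm{tr}_n(z_n^2)\geq\gamma$ for $\omega$-almost every $n$. Hence $\mathrm{tr}_n(1_{(\gamma/2,1]}(z_n))\geq\gamma/2$. Recall Connes' inequality for positive operators \cite[Lemma 1.2.6]{Con76}:
$$\int_0^\infty\|1_{(\sqrt a,\infty)}(z)-1_{(\sqrt a,\infty)}(z')\|_2^2\,da\leq\|z-z'\|_2\|z+z'\|_2.$$
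Together with Claim \ref{cl2}, it yields $\theta_n\in[\gamma/4,\gamma/2]$ such that $f_n=1_{(\theta_n,\infty)}(z_n)$ satisfies $\|[L(s_n),f_n]\|_{\HS}^2/\lambda_n\to0$ for all $s\in S$. The rank $d_n$ of $f_n$ is at least $\gamma\lambda_n/2$, and $f_n\leq4\lambda_n\rho_n/\gamma$. Therefore
\begin{equation}\label{folner}
\|[L(s_n),f_n]\|_{\HS}^2/d_n\to0\quad(s\in S),\qquad\mathsf l(f_n)\leq8d_n/\gamma^2.
\end{equation}

Let $\eta_1,\ldots,\eta_{d_n}\in\M$ be an orthonormal basis of the range of $f_n$. Choose matrix units $(e_{ij})_{i,j\leq d_n}$ in $\M$ whose unit $e_n=\sum_ie_{ii}$ has trace $\gamma^2/32$. Choose also $w_n\in\sU(e_n\M e_n)$ such that all $w_ne_{ij}w_n^*$ commute with all $e_{i'j'}$. Using Subsection \ref{circ} with $\Q=\mathbb C$, put
$$\zeta_n=\sum_i\eta_i\otimes e_{1i},\qquad b_n=W\zeta_n\in\hM,\qquad\pi_n(s)=\sum_{i,j}\langle s_n\eta_j,\eta_i\rangle e_{ij}.$$
We have $\ell_1(\zeta_n)^*\ell_1(\zeta_n)=e_n$ and $\ell_2(\zeta_n^*)^*\ell_2(\zeta_n^*)=\tau(e_{11})\mathsf l(f_n)\leq1/4$. Since $b_n=b_ne_n$, \eqref{fock} gives $e_n/4\leq b_n^*b_n\leq9e_n/4$. Moreover, by \eqref{folner},
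$$\|s_nb_n-b_n\pi_n(s)\|_2^2=\tau(e_{11})\|(1-f_n)L(s_n)f_n\|_{\HS}^2\to0,$$
and likewise for $s_n^*$ and $\pi_n(s)^*$.

Let $b,e,w,\pi(s)\in\hM^\omega$ be the corresponding elements and let $v$ be the polar part of $b$. Then $v^*v=e$, $sv=v\pi(s)$ and $s^*v=v\pi(s)^*$. The contractions $y_s=vw\pi(s)w^*v^*$ therefore commute with $S$. The element $x=vw^*v^*$ is nonzero and satisfies $sx=xy_s$ for all $s\in S$. This contradicts (P4) in $\hM^\omega$.
\end{proof}

\begin{corollary}\label{unitary}
There is $x\in\sU(\hA)$ with $E_{\M^\omega}(x)=0$.
\end{corollary}

\begin{proof}
Let $\alpha$ be the infimum of $\|E_{\M^\omega}(x)\|_2$ over $x\in\sU(\hA)$. It is attained at some $x$, by a diagonal argument, and $\alpha<1$ by Theorem \ref{noncompact}. Put $c=E_{\M^\omega}(x)\in\A$. Applying Lemma \ref{copy} in each coordinate gives $x'\in\sU(\hA)$ with $E_{\M^\omega}(xux')=cuc$ for all $u\in\sU(\A)$. Since $\A$ is a factor, Dixmier's theorem gives
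$$\alpha^2\leq\inf_u\tau(u^*c^*cu\,cc^*)\leq\alpha^4.$$
Hence $\alpha=0$.
\end{proof}

\subsection{Solidity results for products of biexact groups}
We now carry out the spectral gap step. For a sub-$\M$-bimodule $\K\subset L^2\hM$, we write $P_\K$ for the orthogonal projection onto $\K$.

\begin{theorem}\label{alt}
Let $\M=\Q\ot\Pp$ with $\Pp$ a II$_1$ factor, and let $\K\subset L^2\hM$ be a left $\Q$-amenable sub-$\M$-bimodule. For every tensor pair in $\M^\omega$, at least one of the following holds:
\begin{enumerate}
\item $\|P_\K x_n\|_2\to0$ for every $x=(x_n)\in\hA$;
\item $\hB\subseteq(\hQ\ot\Pp)^\omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1) fails for some $x=(x_n)$ with $\|x_n\|\leq1$. Let $\Hh$ and $W$ be as in Subsection \ref{circ}.

\begin{claim}\label{cl4}
There are $\sqrt2$-bounded vectors $\xi_n\in\Hh$ with $\lim_n\|\xi_n\|>0$ and $\|t_n\xi_n-\xi_nt_n\|\to0$ for all $t\in T$.
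\end{claim}

\noindent\emph{Proof of Claim \ref{cl4}.}
Let $\eta_n=P_\K x_n$ and $\varphi_n=\langle\Theta(\cdot)\eta_n,\eta_n\rangle$. These positive functionals on $\langle\M,e_\Q\rangle$ satisfy $\varphi_n|_\M\leq\tau$ and $\lim_n\varphi_n(1)>0$. Since the range of $\Theta$ commutes with the right action,
$$\varepsilon_n:=\max_{t\in T}\|\varphi_n\circ\Ad t_n-\varphi_n\|\leq2\max_{t\in T}\|t_n\eta_n-\eta_nt_n\|_2\to0.$$
Approximate $\varphi_n$ weak$^*$ by positive normal functionals, and each $\varphi_n\circ\Ad t_n-\varphi_n$ by normal functionals of norm at most $\varepsilon_n$. Passing to convex combinations, we obtain a positive normal $\psi_n$ with
$$\|\psi_n\circ\Ad t_n-\psi_n\|\leq\varepsilon_n+1/n\quad(t\in T),\qquad\|(\psi_n-\varphi_n)|_\M\|\leq1/n.$$
Let $\zeta_n\in\Hh$ be the square root of the density of $\psi_n$. By the Powers--St\o rmer inequality, $\|t_n\zeta_n-\zeta_nt_n\|\to0$. Let $q_n\in\M$ be the spectral projection of the density of $\psi_n|_\M$ for the interval $[0,2]$. Then
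$$\psi_n(1-q_n)\leq\tau(1-q_n)+1/n\leq\tfrac12\psi_n(1-q_n)+1/n,$$
so $\psi_n(1-q_n)\leq2/n$. The vectors $\xi_n=q_n\zeta_nq_n$ are $\sqrt2$-bounded and $\|\xi_n-\zeta_n\|\to0$.\hfill$\blacksquare$
\medskip

Define $h_n\in\M_+$ by $\langle a\xi_n,\xi_n\rangle=\tau(ah_n)$. Then $h=(h_n)$ is a nonzero element of $\A$. Also $(W\xi_n)_n$ is a bounded sequence, and it defines an element of $\hA$. Fix $y=(y_{n,k})\in\hB$ with $\|y_{n,k}\|\leq1$. We claim that
\begin{equation}\label{unif}
\lim_n\lim_k\|y_{n,k}\xi_n-\xi_ny_{n,k}\|=0.
\end{equation}
If not, we could choose $k(n)$ so that $(y_{n,k(n)})_n$ belongs to $\B$ and does not asymptotically commute with $(\xi_n)_n$. As $W$ is an isometric bimodule map, this would contradict $[\B,\hA]=0$.

Fix $n$ and write $y_n=y'_n+y''_n$, where $y_n'=E_{\hQ\ot\Pp}(y_n)$. Let $\Pi_l\nearrow1$ be finite rank projections on $L^2\Pp$, acting on the middle leg of $\Hh=L^2\Q\otimes L^2\Pp\otimes L^2\Pp$. Let $\Pi$ be the supremum of the projections they induce on $\Hh^\nu$. The formula $z\xi_n=(z_k\xi_n)_k$ defines a $\|\cdot\|_2$-bounded map $\hM\to\Hh^\nu$. We make three observations.
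\begin{itemize}
\item $\Pi$ fixes $(\xi_ny_{n,k})_k$, because the $\Pi_l$ commute with the right action of $\M$.
\item $\Pi$ fixes $y_n'\xi_n$. This is clear for an elementary tensor of $\hQ\ot\Pp$ in place of $y'_n$, and follows in general by density.
\item $\Pi(y''_n\xi_n)=0$. With $a\otimes_\Q b$ ($a\in\M$, $b\in\Pp$) in place of $\xi_n$, this holds because $y_n''a\perp\hQ\ot\Pp$. It follows in general because $y_n''$ is bounded.
\end{itemize}
Hence $\|y_n''h_n^{1/2}\|_2=\|y_n''\xi_n\|\leq\lim_k\|y_{n,k}\xi_n-\xi_ny_{n,k}\|$. By \eqref{unif}, $y''h=0$ in $\hM^\omega$.

For $u\in\sU(\A)$, the vectors $u_n\xi_n$ also satisfy Claim \ref{cl4}, so $y''uhu^*=0$. As $\A$ is a factor, the supports of the elements $uhu^*$ have supremum $1$. Thus $y''=0$, which proves (2).
\end{proof}

\begin{theorem}\label{upper}
If $G_1,\ldots,G_r$ are icc biexact groups, then $\rk(\Ll(G_1\times\cdots\times G_r))\leq r$.
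\end{theorem}

\begin{proof}
Write $\M=\Ll(G_1\times\cdots\times G_r)=\Q_j\ot\Ll(G_j)$ and put $\M_j=\hQ_j\ot\Ll(G_j)\subset\hM$. The projection of $L^2\hM$ onto $L^2\M_j$ is the supremum, over finite $F\subset G_j$, of the projections restricting the $j$-th coordinate to $F$. So these $r$ projections commute, and their product is the projection onto $L^2\M$. Thus $\|x-E_\M(x)\|_2\leq\sum_j\|x-E_{\M_j}(x)\|_2$ for $x\in\hM$, and therefore $\bigcap_j\M_j^\omega=\M^\omega$.

Let $S_1,\ldots,S_m$ be an $m$-system in $\M^\omega$. Put $\hA_i=S_{\hat\imath}'\cap\hM^\omega$ and $\hB_i=S_i'\cap\hM^\omega$. By Theorem \ref{noncompact}, for every $i$ there is $j=j(i)$ with $\hA_i\not\subset\M_j^\omega$. By Lemma \ref{ao} with $H$ trivial, $L^2\hM\ominus L^2\M_j$ is left $\Q_j$-amenable. So Theorem \ref{alt} gives $\hB_i\subseteq\M_{j(i)}^\omega$.

If $i'\neq i$ then $\hA_{i'}\subseteq\hB_i\subseteq\M_{j(i)}^\omega$, whence $j(i')\neq j(i)$. The map $i\mapsto j(i)$ is therefore injective, and $m\leq r$.
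\end{proof}

\subsection{Relative solidity results}
Let $G$ and $H$ be as in Theorem \ref{C}, and put $\M=\Ll(G)$ and $\D=\Ll(H)$. We first exhibit the free product. Arguments of this kind appear in \cite{CDS23,ACFI26}.

\begin{lemma}\label{free}
The subalgebras $\M$ and $\hD$ of $\hM$ are free over $\D$.
\end{lemma}

\begin{proof}
Let $g_i\in G\setminus H$ and $z_i\in\hD\ominus\D$. Each $z_i$ is represented by a bounded sequence in $\D$ supported outside any prescribed finite subset of $H$. So Proposition \ref{periph}(2) gives $\tau(u_{g_1}z_1\cdots u_{g_l}z_l)=0$. Approximating in $\|\cdot\|_2$ one variable at a time, we may replace the $u_{g_i}$ by arbitrary elements of $\M\ominus\D$. By traciality and induction on the length, all alternating centered words have trace zero.
\end{proof}

Let $\K_1\subset L^2\hM$ be the closed span of $\M(\hD\ominus\D)\M$, and let $P$ be the projection onto $\K_1$. There is a constant $C$ such that
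\begin{equation}\label{rx}
\|Px\|\leq C\|x\|\quad\text{for all }x\in\hM.
\end{equation}
Indeed, after applying a conditional expectation we may assume $x\in\M*_\D\hD$. The projection onto reduced words of length at most $3$ is bounded in operator norm \cite[Sections 3 and 5]{RX06}. For $0\leq a\leq1$, multiplying each reduced word with $j$ letters from $\hD\ominus\D$ by $a^j$ defines a u.c.p.\ map \cite{BD01}. On words of length at most $3$ this map is a quadratic polynomial in $a$, and its linear coefficient is $P$.

Let $(u_i)_{i\in I}$ be the unitaries of a left transversal of $H$ in $G$. For $x\in\hM$ consider the matrix
$$\mathsf m(x)=\big(E_{\hD}(u_i^*xu_j)\big)_{i,j\in I}\in\mathbb B(\ell^2I)\ot\hD.$$
The map $\mathsf m$ is u.c.p. On $\M$ it is the usual inclusion $\M\subset\langle\M,e_\D\rangle=\mathbb B(\ell^2I)\ot\D$, so it is $\M$-bimodular. We write $\Tr$ and $\|\cdot\|_2$ for the canonical trace and norm on these matrix algebras, and we put $E=\mathrm{id}\otimes E_\D$.

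By Lemma \ref{free}, $\K_1$ is the orthogonal sum of the spaces $u_i(L^2\hD\ominus L^2\D)u_j^*$. Thus for $x\in\hM\ominus\M$ we have
$$Px=\sum_{i,j}u_i\mathsf m(x)_{ij}u_j^*,\qquad\mathsf m(Px)=\mathsf m(x),\qquad\|\mathsf m(x)\|_2=\|Px\|_2.$$

\begin{lemma}\label{mult}
Let $x,y\in\K_1\cap\hM$, $X=\mathsf m(x)$ and $Y=\mathsf m(y)$. Then $\|P(xy)\|_2=\|XY-E(XY)\|_2$.
\end{lemma}

\begin{proof}
Suppose first that $X$ and $Y$ have finitely many nonzero entries. In the sum $xy=\sum u_iX_{ij}u_j^*u_{j'}Y_{j'l}u_l^*$, the terms with $j\neq j'$ are orthogonal to $\K_1$ by freeness. The other terms add up to $\sum u_i(XY)_{il}u_l^*$, and the formula follows. In general, apply this to finite truncations of $X$ and $Y$. Remove the truncation of $Y$ first and then that of $X$. At each stage one factor is fixed and bounded while the other converges in $\|\cdot\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
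By Theorem \ref{cty} and Lemma \ref{ao}, the bimodule $L^2\hM\ominus(L^2\M\oplus\K_1)$ is left $\mathbb C$-amenable. Apply Theorem \ref{alt} with $\Q=\mathbb C$. Its second alternative is excluded by Theorem \ref{noncompact}, so
\begin{equation}\label{lengthone}
\|z_n-Pz_n\|_2\to0\quad\text{for every }z=(z_n)\in\hA\text{ with }E_{\M^\omega}(z)=0.
\end{equation}

Let $x$ be given by Corollary \ref{unitary}. We can represent it by contractions $x_n$ with $E_\M(x_n)=0$. To see this, start from unitary lifts $x_n^0$ and put $\delta_n=\|E_\M(x_n^0)\|_2^{1/2}$ and $p_n=1_{[0,\delta_n]}(|E_\M(x_n^0)|)$. Then take $x_n=(x_n^0p_n-E_\M(x_n^0p_n))/(1+\delta_n)$.

Lemma \ref{copy} gives contractions $y_n\in\hM\ominus\M$ such that $y=(y_n)\in\sU(\hA)$ and $E_{\M^\omega}(xuy)=0$ for all $u\in\sU(\A)$. The matrices $X_n=\mathsf m(x_n)$ and $Y_n=\mathsf m(y_n)$ are contractions. Put
$$a_n=X_n^*X_n,\qquad b_n=Y_nY_n^*.$$
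These are positive contractions of trace at most $1$.

\begin{claim}\label{cl5}
We have $\Tr(a_n^2)\to1$ and $\|a_n-E(a_n)\|_2\to0$. Moreover, $\|[c_n,a_n]\|_2\to0$ for every $c=(c_n)\in\A\cup\B$.
\end{claim}

\noindent\emph{Proof of Claim \ref{cl5}.}
By \eqref{rx} and \eqref{lengthone}, the bounded sequences $(Px_n)$ and $(Py_n)$ also represent $x$ and $y$. Since $x^*x=1$ and $P(1)=0$, Lemma \ref{mult} gives $\|a_n-E(a_n)\|_2\to0$.

Let $u\in\sU(\A)$. Applying \eqref{lengthone} to the unitary $xuy$ and using Lemma \ref{mult} again, we get
$$\lim_n\Tr(a_n\,u_nb_nu_n^*)=\lim_n\|X_nu_nY_n\|_2^2\geq1.$$
As $\|a_n\|_2,\|b_n\|_2\leq1$, it follows that $\Tr(a_n^2)\to1$ and $\|a_n-u_nb_nu_n^*\|_2\to0$. Comparing with the case $u=1$ shows that $\|[u_n,a_n]\|_2\to0$.

If $c\in\B$, then $\|[c_n,X_n]\|_2\leq\|[c_n,x_n]\|_2\to0$, and likewise for $X_n^*$. Hence $\|[c_n,a_n]\|_2\to0$.\hfill$\blacksquare$
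\medskip

By the claim, the positive contractions $E(a_n)\in\langle\M,e_\D\rangle$ satisfy $\Tr(E(a_n))\to1$ and $\Tr(E(a_n)-E(a_n)^2)\to0$. Since $\langle\M,e_\D\rangle$ is a factor of type II, there are projections $f_n$ in it with $\Tr(f_n)=1$ and $\|f_n-E(a_n)\|_1\to0$. In particular $\|f_n-a_n\|_2\to0$.

Choose a partial isometry from $e_\D$ onto $f_n$. It has the form $v_ne_\D$ with $v_n\in L^2\M$. Uniformly in $c\in(\M)_1$,
$$\tau(cv_nv_n^*)=\Tr(cf_n)=\Tr(ca_n)+o(1)=\langle(Px_n)c,Px_n\rangle+o(1)=\tau(c)+o(1).$$
Thus $\|v_nv_n^*-1\|_1\to0$. By polar decomposition and the Powers--St\o rmer inequality, there are $w_n\in\sU(\M)$ with $\|v_n-w_n\|_2\to0$. Then $\|a_n-w_ne_\D w_n^*\|_2\to0$. For $c\in\A\cup\B$, Claim \ref{cl5} now gives
$$\|w_n^*c_nw_n-E_\D(w_n^*c_nw_n)\|_2\leq\|[c_n,w_ne_\D w_n^*]\|_2\to0.$$
So $w=(w_n)$ satisfies $w^*(\A\vee\B)w\subseteq\D^\omega$.
\end{proof}

\section{Applications to elementary equivalence and computations of the tensor rank}

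The factor of a non-amenable icc biexact group is solid, and so does not have property Gamma \cite{Oza04}. The same is then true of finite tensor products of such factors \cite[Corollary 2.3]{Con76}.

\begin{proof}[Proof of Theorem \ref{A}]
Amplifications commute with ultrapowers. After replacing $\N_1$ by $\N_1^{1/t}$ we may therefore assume $t=1$. Property Gamma is preserved by elementary equivalence \cite{FHS14}, so $\N=\N_1\ot\cdots\ot\N_m$ does not have it. Hence no $\N_i$ has it either. By Lemma \ref{lower}, Subsection \ref{pairs}(c) and Theorem \ref{upper},
\[m\leq\rk(\N)=\rk(\Ll(G_1\times\cdots\times G_r))\leq r.\qedhere\]
\end{proof}

Corollary \ref{B} is an immediate consequence, and it answers Problem \ref{mainq}.

\begin{proof}[Proof of Corollary \ref{Dcor}]
Lemma \ref{lower} and Theorem \ref{upper} give $\rk(\Ll(H))=r$. By Proposition \ref{periph}(1), Lemma \ref{lower} also applies to $\Ll(H)\subseteq\Ll(G)$, so $\rk(\Ll(G))\geq r$.

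Conversely, let $S_1,\ldots,S_m$ be an $m$-system in $\Ll(G)^\omega$. Theorem \ref{C}, applied to $(S_1,S_{\hat1})$, conjugates the whole system into $\Ll(H)^\omega$. It is still an $m$-system there, by Subsection \ref{pairs}(a). Hence $m\leq r$.

For the last assertion, take a property (T) group hyperbolic relative to $\F_2^r$.
\end{proof}

We close with two questions that our methods do not decide. Theorem \ref{C} places a tensor pair inside the peripheral algebra, but we do not know a first-order way to express that a tensor pair generates the ambient factor.

\begin{problem}
Is $\Ll((\F_2\times\F_2)*\mathbb Z)$ elementarily equivalent to $\Ll(\F_2\times\F_2)$? Both have tensor rank $2$, so neither is elementarily equivalent to $\Ll(\F_2)$.
\end{problem}

\begin{problem}
Suppose $m=r$ in Theorem \ref{A}. After a permutation, is each $\N_i$ elementarily equivalent to an ultraproduct of amplifications of $\Ll(G_i)$?
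\end{problem}

\end{document}
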